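\documentclass[a4paper,11pt]{article}
\usepackage[small]{titlesec}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Absence of a Normal Metal in the Planar Anderson Model with Arbitrary Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

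\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional Anderson model has no phase with both absolutely continuous spectrum and finite conductivity. This holds at every disorder strength and for every non-constant single-site law, the Bernoulli law included. The proof rests on an energy-averaged bound for the response of the Green's function to resampling the potential. It also excludes extended states whose conductivity diverges logarithmically, but not those that spread still faster.
\end{abstract}

\section{Introduction}

A disordered metal has two defining features: its states are extended, and they move diffusively. The first is expressed by absolutely continuous spectrum. The second is expressed by a finite Kubo conductivity, or by a mean square displacement linear in time \cite[Problems 1 and 3]{Simon}. Recent preprints establish both features for the weakly disordered Anderson model in three dimensions \cite{OAI3,QD}. The scaling theory of localization \cite{AALR} predicts that in two dimensions there is no such phase, whatever the strength and the distribution of the random potential.

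For uniformly distributed potentials the two-dimensional spectrum has now been shown to be pure point at every disorder \cite{OAI2}. That proof uses the density of the single-site law in an essential way: it finds truncated Cauchy variables inside the uniform ones and averages over them. The simplest model of an alloy, in which the potential takes two values, has no continuous variable to average over. To our knowledge, no result so far prevents it from being an ordinary metal in the bulk of its spectrum.

The purpose of this note is to rule this out, with no assumption on the law other than that it is not a point mass. We show that at almost every energy $E$ of the absolutely continuous spectrum, the regularized conductivity $\sigma(E,\eta)$ must satisfy
\begin{align}\label{eq:intro}
\lim_{\eta\to0^+}\sigma(E,\eta)=\infty\qquad\text{and}\qquad\int_{0}\frac{\dif\eta}{\eta\,\sigma(E,\eta)}<\infty\,.
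\end{align}
In dynamical terms, a mean square displacement of order $t$, or even $t\log t$, forces the spectrum to be singular. This falls short of the full localization conjecture for singular laws. We exclude neither singular continuous spectrum nor extended states that are superdiffusive in the sense of \eqref{eq:intro}.

We proceed as follows. In Section~\ref{sec:ext} we fix the model and show that an extended state concentrated on few sites makes the Green's function very sensitive to changes of the potential. We then deduce \eqref{eq:intro} from an upper bound on this sensitivity. That bound is proved in Section~\ref{sec:sens}, where an integral over the energy takes the place of the missing average over a continuous coupling constant.

As for earlier work on singular laws in $\ZZ^2$, localization is known near the edge of the spectrum \cite{DS} (see \cite{LLZ} for all dimensions) and, for the symmetric Bernoulli law, at large disorder outside a small set of energies \cite{Li}. The closest statement valid at all energies is the Guarneri--Combes--Last bound \cite{Guarneri,Combes,Last}, by which absolutely continuous states in the plane spread at least diffusively. That bound makes no use of disorder and is compatible with a normal metal; see \cite{KL} for a discussion of its sharpness. The physical mechanism behind our proof is well known: in a two-dimensional conductor the fluctuations of the local density of states grow logarithmically with the length scale \cite{Wegner,Mirlin}, in analogy with the Mermin--Wagner theorem. The main tool, which bounds the total influence of a polynomial by its degree times its variance, is borrowed from the analysis of Boolean functions \cite{OD}.

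\section{Extended states of random Hamiltonians}\label{sec:ext}

Let $(\delta_x)_{x\in\ZZ^d}$ be the position basis of $\ell^2(\ZZ^d)$. We write $|x|$ for the Euclidean norm and $\chi_A$ for the indicator of a set or event $A$.

\begin{defn}\label{def:model}
An \emph{Anderson Hamiltonian} is a random operator $H=H_0+V$ on $\ell^2(\ZZ^d)$ such that:
\begin{itemize}
\item $H_0$ is bounded and self-adjoint, has real matrix elements, and has a translation invariant law.
\item $V$ is multiplication by real i.i.d.\ variables $(V_x)_{x\in\ZZ^d}$, which are independent of $H_0$ and not almost surely constant.
\end{itemize}
\end{defn}

The main example of $H_0$ is the discrete Laplacian. Periodic hopping is included by means of a random shift. We assume neither a rate of decay for the hopping nor any moment of $V_0$. The operator $H$ is self-adjoint on the domain of $V$.

For $z=E+\ii\eta$ with $\eta>0$ we put $R(z):=(H-z)^{-1}$ and $G(x,y;z):=\langle\delta_x,R(z)\delta_y\rangle$. Since $H$ is real, $G(x,y;z)=G(y,x;z)$. We abbreviate
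\[
g(z):=G(0,0;z)\,,\qquad \psi_z(x):=G(x,0;z)\,,\qquad u_z(x):=\Im\psi_z(x)\,.
\]
Let $\rho(E):=\Im g(E+\ii0)$ where the boundary value exists and is finite, and $\rho(E):=0$ elsewhere. Thus $\rho/\pi$ is the density of the absolutely continuous part of the spectral measure of $\delta_0$. For this and other standard facts about Borel transforms and random operators we refer to \cite{AW}.

\begin{defn}
The set of \emph{extended energies} is $\Sigma_{\ac}:=\{E\in\RR:\PP(\rho(E)>0)>0\}$.
\end{defn}

By Fubini's theorem and translation invariance, $H$ almost surely has no absolutely continuous spectrum in a Borel set $S$ if and only if $S\cap\Sigma_{\ac}$ is a Lebesgue null set.

We first note that at an extended energy, half of the weight of $\psi_z$ lies in its imaginary part.

\begin{lem}\label{lem:half}
For almost every $E$, almost surely, $g(E+\ii\eta)$ has a finite limit as $\eta\to0^+$, and
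\[
\eta\norm{\psi_{E+\ii\eta}}^2\to\rho(E)\,,\qquad \eta\norm{u_{E+\ii\eta}}^2\to\tfrac12\rho(E)\,.
\]
\end{lem}
\begin{proof}
The resolvent identity gives $\eta\norm{\psi_z}^2=\Im g(z)$. The symmetry of $G$ gives $\sum_x\psi_z(x)^2=\langle\delta_0,R(z)^2\delta_0\rangle=g'(z)$. Since $2(\Im w)^2=|w|^2-\Re w^2$, we obtain
\[
2\eta\norm{u_z}^2=\Im g(z)-\eta\Re g'(z)\,.
\]
For each realization, $g$ has a finite non-tangential limit at almost every $E$. At such an $E$, Cauchy's estimate for $g-g(E+\ii0)$ on the disc of radius $\eta/2$ about $E+\ii\eta$ shows that $\eta g'(E+\ii\eta)\to0$. Fubini's theorem exchanges the order of the quantifiers.
\end{proof}

Changing $V_x$ may have little effect on $g$ when $G(x,x;z)$ is very large. We therefore have to discard such resonant sites.

\begin{defn}
Given $M>0$ and $z$, a site $x$ is \emph{regular} if $|V_x|\le M$ and $|G(x,x;z)|\le M$. The set of all other sites is denoted by $B_M(z)$.
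\end{defn}

\begin{lem}\label{lem:bad}
For almost every $E$ and every $\varepsilon>0$,
\[
\lim_{M\to\infty}\limsup_{\eta\to0^+}\PP\big(\eta\norm{\chi_{B_M(z)}\psi_z}^2>\varepsilon\big)=0\qquad(z=E+\ii\eta)\,.
\]
\end{lem}
\begin{proof}
Let $P_{\ac}$ be the projection onto the absolutely continuous subspace of $H$. It is a measurable and translation covariant function of $H$. Put $\psi^{\ac}_z:=R(z)P_{\ac}\delta_0$. Then $\eta\norm{\psi_z-\psi_z^{\ac}}^2$ is the imaginary part of the Borel transform of a singular measure. For almost every $E$ it therefore tends to zero almost surely, and it suffices to prove the claim with $\psi^{\ac}_z$ in place of $\psi_z$.

By the spectral theorem,
\[
\rho_\eta(E):=\eta\norm{R(z)P_{\ac}\delta_0}^2=\eta\norm{R(z)^*P_{\ac}\delta_0}^2=\frac1\pi\int_\RR\frac{\eta\,\rho(E')}{(E-E')^2+\eta^2}\dif E'\,.
\]
Since $\int\EE[\rho(E)]\dif E\le\pi$, the map $E\mapsto\rho(E)$ is Bochner integrable with values in $L^1(\PP)$. Almost every $E$ is a Lebesgue point of this map, and at such a point
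\begin{align}\label{eq:L1}
\EE\big[|\rho_\eta(E)-\rho(E)|\big]\to0\qquad(\eta\to0^+)\,.
\end{align}

Next we use the mass transport principle \cite[Chapter 8]{LP}, which here just means translating the $x$-th term of a sum by $-x$:
\begin{align*}
\EE\big[\eta\norm{\chi_{B_M(z)}\psi^{\ac}_z}^2\big]
&=\eta\sum_x\EE\big[\chi_{\{x\in B_M(z)\}}|\langle\delta_x,R(z)P_{\ac}\delta_0\rangle|^2\big]\\
&=\eta\sum_x\EE\big[\chi_{\{0\in B_M(z)\}}|\langle\delta_0,R(z)P_{\ac}\delta_{-x}\rangle|^2\big]
=\EE\big[\chi_{\{0\in B_M(z)\}}\,\rho_\eta(E)\big]\,.
\end{align*}
By \eqref{eq:L1} and Lemma~\ref{lem:half}, the upper limit of the last expression as $\eta\to0^+$ is at most
\[
\EE\big[\rho(E)\,\chi_{\{|V_0|>M\}\cup\{|g(E+\ii0)|\ge M\}}\big]\,.
\]
This tends to zero as $M\to\infty$ by dominated convergence. Markov's inequality finishes the proof.
\end{proof}

We now introduce the quantity on which the argument turns. From here on, $M$ is an integer so large that the law $\nu_M$ of $V_0$ conditioned on $|V_0|\le M$ is defined and has positive variance.

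\begin{defn}\label{def:infl}
Let $(V'_x)_x$ be i.i.d.\ with law $\nu_M$ and independent of $H$. If $|V_x|\le M$, let $H^x$ be obtained from $H$ by replacing $V_x$ with $V'_x$. Otherwise let $H^x:=H$. A superscript $x$ on any function of $H$ denotes its value at $H^x$. The \emph{total influence} at $z$ is
\[
I_M(z):=\sum_{x\in\ZZ^d}\EE\big[|F(z)-F^x(z)|^2\big]\,,\qquad\text{where}\quad F(z):=\frac{g(z)}{1-\ii g(z)}\,.
\]
\end{defn}

\begin{lem}\label{lem:lower}
There is $c_M>0$ such that for all $z$ in the upper half-plane,
\[
I_M(z)\ge c_M\,\EE\Big[\chi_{\{|g(z)|\le M\}}\sum_{x\notin B_M(z)}u_z(x)^4\Big]\,.
\]
\end{lem}
\begin{proof}
We suppress $z$. Suppose that $|g|\le M$ and that $x$ is regular. Put $\lambda:=V'_x-V_x$, so that $|\lambda|\le2M$. The rank-one perturbation formula and the symmetry of $G$ give
\begin{align}\label{eq:rankone}
g-g^x=\frac{\lambda\,G(0,x)G(x,0)}{1+\lambda G(x,x)}=\frac{\lambda\,\psi(x)^2}{1+\lambda G(x,x)}\,.
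\end{align}
Hence
\[
s:=|g-g^x|\ \ge\ s_0:=\frac{|\lambda|\,u(x)^2}{1+2M^2}\,.
\]
The operator $(R-R^*)/2\ii$ is positive, and by symmetry its matrix elements are $\Im G(x,y)$. Thus $u(x)^2\le\Im g\cdot\Im G(x,x)\le M^2$, which implies $s_0\le M$. We have $|1-\ii g|\le1+M$ and $|1-\ii g^x|\le1+M+s$, and $s/(1+M+s)$ increases with $s$. Therefore
\[
|F-F^x|=\frac{s}{|1-\ii g|\,|1-\ii g^x|}\ge\frac{s}{(1+M)(1+M+s)}\ge\frac{s_0}{(1+M)(1+2M)}\,.
\]
Whatever the value of $V_x$, the mean of $\lambda^2$ over $V'_x$ is at least the variance of $\nu_M$. Squaring, averaging and summing over $x$ proves the claim.
\end{proof}

The bound in the opposite direction is deferred to Section~\ref{sec:sens}.

\begin{lem}\label{lem:upper}
For every $M$ as above,
\begin{align}\label{eq:upper}
\int_0^1\int_\RR I_M(E+\ii\eta)\dif E\dif\eta\le\pi(4M+11)\,.
\end{align}
Moreover, for almost every $E$,
\begin{align}\label{eq:upperE}
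\int_0^1I_M(E+\ii\eta)\dif\eta<\infty\qquad\text{and}\qquad\lim_{\eta\to0^+}\eta\,I_M(E+\ii\eta)=0\,.
\end{align}
\end{lem}

\begin{rem}
The trivial bound on $\int\norm{\psi_{E+\ii\eta}}^2\dif E$ is of order $1/\eta$, which just fails to be integrable at zero. A wave spread over a diffusive area in the plane has $\sum_x u_z(x)^4$ of this same order. The gain of a logarithm in \eqref{eq:upper} is therefore exactly what is needed in two dimensions.
\end{rem}

\subsection{The conductivity in two dimensions}

Up to a constant factor, the Kubo--Greenwood conductivity at Fermi energy $E$ is the limit as $\eta\to0^+$ of
\[
\sigma(E,\eta):=\eta^2\sum_x|x|^2\,\EE\big[|G(x,0;E+\ii\eta)|^2\big]\in[0,\infty]\,,
\]
see \cite{AG}. For a bounded Borel function $f$, the averaged mean square displacement of the wave packet $f(H)\delta_0$ is
\[
\langle X^2\rangle_{f,T}:=\frac2T\int_0^\infty\ee^{-2t/T}\sum_x|x|^2\,\EE\big[|\langle\delta_x,\ee^{-\ii tH}f(H)\delta_0\rangle|^2\big]\dif t\,.
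\]
We use the convention $1/\infty=0$. An integral written with only one limit is taken over a sufficiently small neighborhood of that limit.

We can now state the main theorem.

\begin{thm}\label{thm:main}
Let $H$ be an Anderson Hamiltonian on $\ell^2(\ZZ^2)$.
\begin{enumerate}
\item[(a)] For almost every $E\in\Sigma_{\ac}$,
\[
\lim_{\eta\to0^+}\sigma(E,\eta)=\infty\qquad\text{and}\qquad\int_0\frac{\dif\eta}{\eta\,\sigma(E,\eta)}<\infty\,.
\]
\item[(b)] Let $f$ be a bounded Borel function equal to $1$ on an open interval $\Delta$. If $H$ has absolutely continuous spectrum in $\Delta$ with positive probability, then
\[
\lim_{T\to\infty}\frac{\langle X^2\rangle_{f,T}}{T}=\infty\qquad\text{and}\qquad\int^\infty\frac{\dif T}{\langle X^2\rangle_{f,T}}<\infty\,.
\]
\end{enumerate}
\end{thm}

Thus, almost surely, the spectrum is singular on the set of energies where $\liminf_{\eta\to0^+}\sigma(E,\eta)$ is finite, and also on the set where $\sigma(E,\eta)=O(\log(1/\eta))$. Likewise, it is singular in $\Delta$ if $\langle X^2\rangle_{f,T}=O(T)$ along a single sequence of times tending to infinity, or if $\langle X^2\rangle_{f,T}=O(T\log T)$.

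The geometry of the plane enters only at the last step. Before that, the argument concerns the number of sites occupied by a state. For $\varphi\in\ell^2(\ZZ^d)$ define
\[
\mathcal N(\varphi):=\min\big\{|\Lambda|:\Lambda\subset\ZZ^d,\ \norm{\chi_{\Lambda^c}\varphi}^2\le\tfrac14\norm{\varphi}^2\big\}\,.
\]

\begin{prop}\label{prop:volume}
Let $H$ be an Anderson Hamiltonian in any dimension. For almost every $E$ the following holds. If $n:(0,1)\to[1,\infty]$ is measurable and
\begin{align}\label{eq:hyp}
\liminf_{\eta\to0^+}\PP\big(\rho(E)>0\ \text{ and }\ \mathcal N(\psi_{E+\ii\eta})\le n(\eta)\big)>0\,,
\end{align}
then there are an integer $M$ and a constant $c>0$ such that
\begin{align}\label{eq:key}
I_M(E+\ii\eta)\ge\frac{c}{\eta^2n(\eta)}\qquad\text{for all small }\eta\,.
\end{align}
Consequently $\eta\,n(\eta)\to\infty$ and $\int_0\eta^{-2}n(\eta)^{-1}\dif\eta<\infty$.
\end{prop}
\begin{proof}
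Fix $E$ outside the null sets of Lemmas~\ref{lem:half} and \ref{lem:bad}, and outside those of Lemma~\ref{lem:upper} for all integers $M$. Write $z=E+\ii\eta$ and $\rho=\rho(E)$. Choose $p>0$ so that the event in \eqref{eq:hyp} has probability at least $5p$ for all small $\eta$. Then choose $m>0$ with $\PP(0<\rho<m)\le p$.

By Lemmas~\ref{lem:half} and \ref{lem:bad} we may fix $M$ so that, for all small $\eta$, each of the inequalities
\[
|g(z)|\le M\,,\qquad \eta\norm{\chi_{B_M(z)}\psi_z}^2\le\frac m{16}\,,\qquad \eta\norm{u_z}^2-\frac\eta4\norm{\psi_z}^2\ge\frac\rho4-\frac m{16}
\]
fails with probability at most $p$. Hence, with probability at least $p$, all three hold, $\rho\ge m$, and there is a finite set $\Lambda$ with $|\Lambda|\le n(\eta)$ and $\norm{\chi_{\Lambda^c}\psi_z}^2\le\frac14\norm{\psi_z}^2$. Since $|u_z|\le|\psi_z|$ pointwise, on this event
\[
\eta\sum_{x\in\Lambda\setminus B_M(z)}u_z(x)^2\ge\eta\norm{u_z}^2-\frac\eta4\norm{\psi_z}^2-\eta\norm{\chi_{B_M(z)}\psi_z}^2\ge\frac m8\,.
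\]
By the Cauchy--Schwarz inequality,
\[
\sum_{x\notin B_M(z)}u_z(x)^4\ge\frac{m^2}{64\,\eta^2n(\eta)}
\]
on the same event. Lemma~\ref{lem:lower} now gives \eqref{eq:key} with $c=c_Mpm^2/64$. The last two assertions follow from \eqref{eq:upperE}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be bounded and equal to $1$ on $\Delta$, and put
\[
\varphi_z:=R(z)f(H)\delta_0\,,\qquad\sigma_f(E,\eta):=\eta^2\sum_x|x|^2\,\EE\big[|\varphi_{E+\ii\eta}(x)|^2\big]\,.
\]
We claim that for almost every $E\in\Sigma_{\ac}\cap\Delta$,
\begin{align}\label{eq:claim}
\lim_{\eta\to0^+}\sigma_f(E,\eta)=\infty\qquad\text{and}\qquad\int_0\frac{\dif\eta}{\eta\,\sigma_f(E,\eta)}<\infty\,.
\end{align}
Part (a) is the case $f=1$, $\Delta=\RR$.

Fix $E\in\Sigma_{\ac}\cap\Delta$ for which Lemma~\ref{lem:half} and Proposition~\ref{prop:volume} apply. There are $m,p>0$ with $\PP(\rho(E)>m)\ge3p$. By Lemma~\ref{lem:half}, for small $\eta$ the event
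\[
\{\rho(E)>0\}\cap\{\eta\norm{\psi_z}^2\ge m\}
\]
has probability at least $2p$. Define
\begin{align}\label{eq:radius}
L(\eta)^2:=1+\frac{16\,\sigma_f(E,\eta)}{mp\,\eta}\,,\qquad\Lambda:=\{x:|x|\le L(\eta)\}\,.
\end{align}
By Markov's inequality, $\eta\norm{\chi_{\Lambda^c}\varphi_z}^2\le m/16$ except with probability at most $p$. (If $L(\eta)=\infty$, then $\Lambda^c$ is empty.)

Since $1-f$ vanishes near $E$, the norm $\norm{\psi_z-\varphi_z}$ is bounded by a deterministic constant independent of $\eta$. So for small $\eta$ we have $\sqrt\eta\,\norm{\psi_z-\varphi_z}\le\sqrt m/4$. With probability at least $p$ we then have $\rho(E)>0$ and
\[
\sqrt\eta\,\norm{\chi_{\Lambda^c}\psi_z}\le\tfrac12\sqrt m\le\tfrac12\sqrt\eta\,\norm{\psi_z}\,.
\]
This verifies \eqref{eq:hyp} with $n(\eta):=(3L(\eta))^d$.

For $d=2$ we have $\eta\,n(\eta)=9\eta+144\,\sigma_f(E,\eta)/(mp)$. Proposition~\ref{prop:volume} first shows that $\sigma_f(E,\eta)\to\infty$. It follows that $\eta\,n(\eta)\le C\sigma_f(E,\eta)$ for small $\eta$, and the proposition then gives the integral bound in \eqref{eq:claim}.

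We turn to (b), where $\Sigma_{\ac}\cap\Delta$ has positive measure by assumption. Since $R(z)=\ii\int_0^\infty\ee^{\ii zt}\ee^{-\ii tH}\dif t$, Plancherel's theorem gives
\begin{align}\label{eq:planch}
\int_\RR\sigma_f(E,\eta)\dif E=\pi\eta\,\langle X^2\rangle_{f,1/\eta}\,.
\end{align}
The first assertion follows from \eqref{eq:claim}, \eqref{eq:planch} and Fatou's lemma.

For the second, \eqref{eq:claim} provides a set $S$ of finite positive measure and constants $\eta_0,K>0$ such that $\int_0^{\eta_0}(\eta\,\sigma_f(E,\eta))^{-1}\dif\eta\le K$ for all $E\in S$. By the Cauchy--Schwarz inequality and \eqref{eq:planch},
\[
\frac{|S|^2}{\pi\eta\,\langle X^2\rangle_{f,1/\eta}}\le\int_S\frac{\dif E}{\sigma_f(E,\eta)}\,.
\]
We integrate against $\dif\eta/\eta$ over $(0,\eta_0)$ and substitute $T=1/\eta$. This yields
\[
\int_{1/\eta_0}^\infty\frac{\dif T}{\langle X^2\rangle_{f,T}}\le\frac{\pi K}{|S|}\,.\qedhere
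\]
\end{proof}

It is instructive to set this proof beside the Guarneri--Combes--Last argument. There, a state with bounded spectral density spends a bounded total time at each site, so by time $T$ it must have covered at least a constant times $T$ sites. A diffusing packet in the plane does just that. Here we add that each of those sites scatters, so that the packet transmits information about them back to the origin. Lemma~\ref{lem:upper} limits the total amount transmitted over all time scales, whereas a diffusive packet would contribute a fixed amount on every dyadic scale.

\begin{rem}
Time-reversal symmetry is essential in \eqref{eq:rankone}. In a magnetic field the product $G(0,x)G(x,0)$ may be small although $G(x,0)$ is not, as happens along a chiral channel. Lemma~\ref{lem:upper} does not use the reality of $H_0$, but we have no substitute for Lemma~\ref{lem:lower} in that setting.
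\end{rem}

\section{Sensitivity to the disorder}\label{sec:sens}

This section contains the proof of Lemma~\ref{lem:upper}. The idea is that in time $t$ a particle scatters only $O(t)$ times, so its return amplitude is essentially a polynomial of degree $O(t)$ in the potential.

We recall the Hoeffding--Efron--Stein decomposition \cite{ES}, \cite[Section 8.3]{OD}. A square-integrable function $h$ of countably many independent variables is an orthogonal sum $h=\sum_Sh_S$ over finite sets $S$ of indices. Here $h_S$ depends only on the variables in $S$ and has mean zero in each of them. If $h$ depends only on the variables in $S'$, then $h_S=0$ unless $S\subseteq S'$. If $h^x$ is obtained by resampling the $x$-th variable, then
\begin{align}\label{eq:ES}
\sum_x\EE\big[|h-h^x|^2\big]=2\sum_S|S|\,\norm{h_S}_2^2=2\sum_{k\ge0}\ \sum_{|S|>k}\norm{h_S}_2^2\,.
\end{align}

We apply this to the return amplitude in the presence of an absorber at the origin. Let $P_0$ be the projection onto $\delta_0$, and put
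\[
H_*:=H-\ii P_0\,,\qquad a(t):=\langle\delta_0,\ee^{-\ii tH_*}\delta_0\rangle\qquad(t\ge0)\,.
\]
The semigroup $\ee^{-\ii tH_*}$ is contractive and $\delta_0$ lies in the domain of $H_*$. Since $\frac{\mathrm d}{\mathrm dt}\norm{\ee^{-\ii tH_*}\delta_0}^2=-2|a(t)|^2$, every realization satisfies
\begin{align}\label{eq:absorb}
\int_0^\infty|a(t)|^2\dif t\le\frac12\,.
\end{align}
By the rank-one formula,
\[
F(z)=\langle\delta_0,(H_*-z)^{-1}\delta_0\rangle=\ii\int_0^\infty\ee^{\ii zt}a(t)\dif t\,.
\]
Plancherel's theorem therefore gives
\begin{align}\label{eq:time}
\int_\RR I_M(E+\ii\eta)\dif E=2\pi\int_0^\infty\ee^{-2\eta t}J_M(t)\dif t\,,\qquad J_M(t):=\sum_x\EE\big[|a(t)-a^x(t)|^2\big]\,.
\end{align}

\begin{lem}\label{lem:degree}
For all $t>0$,
\[
J_M(t)\le2\big(1+(4M+1)t\big)\,\EE\big[|a(t)|^2\big]+4\ee^{-t}\,.
\]
\end{lem}
\begin{proof}
Condition on $H_0$, on the set $A:=\{x:|V_x|\le M\}$, and on $(V_x)_{x\notin A}$. The remaining variables $(V_x)_{x\in A}$ are i.i.d.\ with law $\nu_M$, and $H\mapsto H^x$ resamples one of them. It suffices to prove the bound for the conditional expectations.

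Write $H_*=K+W$ with $W:=\chi_AV$. Then $\norm W\le M$, and the contraction semigroup $U_s:=\ee^{-\ii sK}$ is fixed by the conditioning. The Dyson series reads $a(t)=\sum_{j\ge0}a_j(t)$, where
\[
a_j(t):=(-\ii)^j\int_{0<s_1<\dots<s_j<t}\langle\delta_0,U_{t-s_j}WU_{s_j-s_{j-1}}W\cdots WU_{s_1}\delta_0\rangle\dif s_1\cdots\dif s_j
\]
and $|a_j(t)|\le(Mt)^j/j!$.

If $W$ is restricted to a finite box, $a_j(t)$ becomes a polynomial of degree at most $j$ in finitely many of the $V_x$. Each of its monomials involves at most $j$ variables, so its components with $|S|>j$ vanish. As the box grows, the restrictions converge strongly to $W$. The polynomials then converge to $a_j(t)$ pointwise and boundedly, hence in $L^2$. It follows that $(a_j(t))_S=0$ whenever $|S|>j$.

For $h:=a(t)$ and every $k\ge0$ we conclude that
\[
\sum_{|S|>k}\norm{h_S}_2^2\le\Big\|\sum_{j>k}a_j(t)\Big\|_2^2\le\Big(\sum_{j>k}\frac{(Mt)^j}{j!}\Big)^2\le4^{-k}\ee^{4Mt}\,.
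\]
We use this in \eqref{eq:ES} for $k\ge k_0:=\lceil(4M+1)t\rceil$, and the bound $\norm h_2^2$ for $k<k_0$. The result is
\[
\sum_x\EE\big[|h-h^x|^2\big]\le2k_0\norm h_2^2+\tfrac83\,4^{-k_0}\ee^{4Mt}\,.
\]
Since $k_0\le1+(4M+1)t$ and $4^{-k_0}\le\ee^{-(4M+1)t}$, this is the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
We integrate \eqref{eq:time} over $\eta\in(0,1)$ and use $\int_0^1\ee^{-2\eta t}\dif\eta\le\min(1,1/(2t))$. Together with Lemma~\ref{lem:degree} and \eqref{eq:absorb}, this gives
\[
\int_0^1\int_\RR I_M(E+\ii\eta)\dif E\dif\eta\le2\pi\int_0^\infty\Big((4M+3)\,\EE\big[|a(t)|^2\big]+4\ee^{-t}\Big)\dif t\le\pi(4M+11)\,.
\]
This is \eqref{eq:upper}. The first statement in \eqref{eq:upperE} follows by Fubini's theorem.

For the second, consider the cone $\Gamma_E:=\{E'+\ii\eta':|E'-E|<\eta'<1\}$ and the area integral
\[
Q(E):=\iint_{\Gamma_E}I_M(E'+\ii\eta')\,\frac{\dif E'\dif\eta'}{\eta'}\,.
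\]
The integral $\int Q(E)\dif E$ is twice the left side of \eqref{eq:upper}, so $Q(E)<\infty$ for almost every $E$.

Each $F-F^x$ is holomorphic, so $I_M$ has the sub-mean value property. For $\eta<2/3$, the open disc $D_\eta$ of radius $\eta/2$ about $E+\ii\eta$ lies in $\Gamma_E\cap\{\eta'<3\eta/2\}$. Hence
\[
\eta\,I_M(E+\ii\eta)\le\frac4{\pi\eta}\iint_{D_\eta}I_M\dif E'\dif\eta'\le\frac6\pi\iint_{\Gamma_E\cap\{\eta'<3\eta/2\}}I_M\,\frac{\dif E'\dif\eta'}{\eta'}\,.
\]
The right side tends to zero with $\eta$ whenever $Q(E)<\infty$.
\end{proof}

\paragraph{A consequence in three dimensions.}

Where a normal metal does exist, the same estimates give a lower bound on the probability of return. This is not needed for Theorem~\ref{thm:main}. The quantity $2|a(t)|^2$ is the rate at which the particle is absorbed at its starting point. For a random walk in $\ZZ^3$ the corresponding rate decays like $t^{-3/2}$, and the next statement shows that the quantum exponent cannot be larger.

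\begin{prop}
Let $H$ be an Anderson Hamiltonian on $\ell^2(\ZZ^3)$. Suppose that $\limsup_{\eta\to0^+}\sigma(E,\eta)<\infty$ on a subset of $\Sigma_{\ac}$ of positive measure. Then
\[
\int_0^\infty t^{1/2}\,\EE\big[|a(t)|^2\big]\dif t=\infty\,.
\]
\end{prop}
\begin{proof}
For almost every $E$ in that subset, the argument following \eqref{eq:radius}, with $f=1$, verifies \eqref{eq:hyp} with $n(\eta)=(3L(\eta))^3=O(\eta^{-3/2})$. By \eqref{eq:key}, $I_M(E+\ii\eta)\ge c\,\eta^{-1/2}$ for small $\eta$, where $M$ and $c$ depend on $E$. Some integer $M$ serves for a set of energies of positive measure, and for this $M$,
\[
\int_0^1\int_\RR\eta^{-1/2}I_M(E+\ii\eta)\dif E\dif\eta=\infty\,.
\]
On the other hand, $\int_0^1\eta^{-1/2}\ee^{-2\eta t}\dif\eta\le C(1+t)^{-1/2}$. By \eqref{eq:time}, Lemma~\ref{lem:degree} and \eqref{eq:absorb}, the same double integral is at most $C_M\big(1+\int_0^\infty t^{1/2}\,\EE[|a(t)|^2]\dif t\big)$.
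\end{proof}

\end{document}
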